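# Approximation of Yang–Mills metrics on a projective manifold by the Narasimhan–Seshadri metrics of its curves

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n\ge2$, and let $E$ be a slope stable holomorphic bundle of rank $r\ge 2$ on $X$. By the theorem of Donaldson, Uhlenbeck and Yau [Do1, Do2, UY], $E$ carries a Yang–Mills (Hermitian–Einstein) metric $h$. We write $Met(E)$ for the set of smooth Hermitian metrics with the same determinant as $h$. Each of them is $he^\sigma$, with $\sigma$ Hermitian and trace free, and $|\sigma|=(\operatorname{tr}\sigma^2)^{1/2}$ is its pointwise distance to $h$.

One would like to obtain $h$ from objects closer to algebraic geometry. On a curve there are two ways to do this. By Narasimhan and Seshadri [NS], the metric comes from a projective unitary representation of the fundamental group. It is also a limit of metrics induced from the spaces $H^0(E(\ell))$. C. Drouet [Dr] approached this by comparing the functionals of Donaldson and of Kempf–Ness on compact sets of metrics, and X. Wang [Wa] proved the convergence of the true Kempf–Ness minimizers, in every dimension.

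In higher dimension, the other classical way to study $E$ is to restrict it to curves $Z$ of large degree. Stability survives restriction, by theorems of Mehta–Ramanathan [MR], Bogomolov [Bo] and Langer [La]. Thus $E|_Z$ has two canonical metrics: $h|_Z$, and its Narasimhan–Seshadri metric $h_Z$. The restriction theorems do not compare them. Nor is $h|_Z$ pointwise an approximate solution on $Z$, since its curvature along $Z$ does not become small as the degree grows. We prove that the two metrics are nevertheless asymptotically equal.

Suppose that $\omega$ is the Chern form of a Hermitian line bundle $L$, and that $Z$ is cut out transversally by $n-1$ sections $s$ of $L^k$. In §2 we define a number $\kappa(s)\ge\log k$, which is essentially the logarithm of the inverse distance from $s$ to the discriminant.

**Theorem** (cf. Theorem 3.2). *There are $k_0$ and $C$ such that, for every such curve with $k\geq k_0$, the bundle $E|_Z$ is stable and $h_Z=he^\sigma$ satisfies*
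$$\sup_Z|\sigma|\le C\Big(\big(\tfrac{\kappa}{k}\big)^{\frac1{n+2}}+\tfrac{\kappa\log k}{k}\Big).$$

For almost every sequence of random curves one has $\kappa=O(\log k)$. This gives the following result.

**Theorem** (cf. Corollary 3.3). *For almost every sequence $(Z_k)$ of random complete intersection curves, and for all stable bundles $E$ at once, the Narasimhan–Seshadri metrics of $E|_{Z_k}$ converge uniformly to the Yang–Mills metric of $E$. The connections converge in mean square, at the rate $\sqrt{\log k/k}$.*

When $c_1(E)=0$, the Yang–Mills connection of $E$ is therefore a limit of flat unitary connections on curves. To our knowledge, no convergence result of this kind was known.

The proof rests on an a priori estimate that holds on any compact Kähler manifold.

**Theorem** (cf. Theorem 3.1). *Let $\omega_\psi=\omega+dd^c\psi$ be any Kähler form in the class of $\omega$, and put $\delta=\sup\psi-\inf\psi$. Its Yang–Mills metric $he^\sigma$, normalized in $Met(E)$, satisfies*
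$$\|\sigma\|_{L^2(\omega_\psi^n)}\le C(\sqrt\delta+\delta),$$
*with $C$ independent of $\psi$.*

The uniform estimates for Yang–Mills metrics that we know of assume more about the Kähler forms. They require either uniform equivalence, as in [Kl], or the entropy bounds behind the Sobolev inequalities of Guo, Phong, Song and Sturm [GPSS], as in [GP]. Those works let the class vary. We fix the class and assume nothing about the curvature or the volume form. We need this freedom, because we apply the estimate to forms concentrated along a curve.

Our starting point is due to Donaldson [Do1, Do2]. He compared his functional on a manifold with the functional on a hypersurface by integrating a Bott–Chern form by parts, and he controlled the error along the heat flow. Here we run the flow only for a time equal to the oscillation of the potential. The energy it dissipates then pays for the error, for an arbitrary initial metric. The scalar form of the integration by parts appears in the variation of eigenvalues computed in [AJK]. On a Riemann surface, H. Liu [Li] compares spectra through the oscillation of a potential. The distance to the discriminant was used to study random submanifolds by Ancona and Gayet [AG].

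We do not claim that the exponent $1/(n+2)$ is optimal, and we do not treat strictly semistable bundles or singular sheaves. These are the natural next questions.

# Part I. Yang–Mills metrics on manifolds and on curves

This part fixes the notation and recalls the facts that we use. The letters $C,c$ denote positive constants depending only on $(X,\omega,E)$ and, when it is present, on $L$. We put
$$m=n-1,\qquad V=\int_X\omega^n,\qquad dd^c=\tfrac i{2\pi}\partial\bar\partial,\qquad \Omega(t)=\sqrt t+t .$$

## 1. The Donaldson functional

### 1.1 Two kinds of positive currents

We integrate against a closed positive current $T$ in the class of $\omega^m$, of one of two kinds.

**(A)** $T=\omega_1\wedge\dots\wedge\omega_m$, where $\omega_i=\omega+dd^c\psi_i\ge0$ and the $\psi_i$ are smooth with $0\le\psi_i\le\delta$. We call $T$ a *$\delta$-product*. The number $\delta>0$ need not be small.

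**(B)** $T=k^{-m}[Z]$, where $Z$ is a curve as in §2. Functions and metrics are then defined on $Z$ only, and we use the index $Z$ in place of $T$.

In both cases the measure $\mu_T=\omega\wedge T$ has mass $V$. We write $\|\cdot\|_\mu$ for the norm of $L^2(\mu)$. For a real Lipschitz function $u$ and a Hermitian endomorphism $\sigma$, set
$$\mathcal E_T(u)=\int du\wedge d^cu\wedge T,\qquad q(\sigma)=\tfrac i{2\pi}\operatorname{tr}(\partial\sigma\wedge\bar\partial\sigma),\qquad \mathcal E_T(\sigma)=\int q(\sigma)\wedge T .$$
Derivatives of $\sigma$ are taken with the Chern connection of $h$.

Let $\Phi_{h'}$ be the trace free part of $\frac i{2\pi}F_{h'}$, and put $\Phi=\Phi_h$. Then $\Phi\wedge\omega^m=0$. Since $\Phi$ is smooth, $|\Phi\wedge T|\le C\mu_T$ for every $T$.

### 1.2 The functional

The Donaldson functional [Do1, Si] is defined by $\mathcal M_T(h)=0$ and
$$\frac d{dt}\mathcal M_T(h_t)=\int\operatorname{tr}(h_t^{-1}\dot h_t\,\Phi_{h_t})\wedge T .$$
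It is convex along the paths $h'e^{t\sigma}$, so a solution of $\Phi_{h'}\wedge T=0$ minimizes it.

We have $\Phi_{he^\sigma}=\Phi+\frac i{2\pi}\bar\partial(e^{-\sigma}\partial e^\sigma)$. At a given point, choose a unitary basis in which $\sigma$ is diagonal with eigenvalues $\sigma_a$. Put $x_{ab}=\sigma_a-\sigma_b$ and $q_{ab}=\frac i{2\pi}(\partial\sigma)_{ab}\wedge\overline{(\partial\sigma)_{ab}}\geq 0$. Then
$$\operatorname{tr}\big(\sigma(\Phi_{he^\sigma}-\Phi)\big)=-\tfrac12dd^c|\sigma|^2+\sum_{a,b}\frac{1-e^{-x_{ab}}}{x_{ab}}\,q_{ab}.$$
Since $\sum_a q_{aa}\ge d|\sigma|\wedge d^c|\sigma|$, it follows that, wherever $\sigma\neq0$,
$$|\sigma|\,dd^c|\sigma|\ \ge\ \operatorname{tr}\big(\sigma(\Phi-\Phi_{he^\sigma})\big).\tag{1.1}$$
Applying the same identity to $t\sigma$ and integrating in $t$ gives Donaldson's formula
$$\mathcal M_T(he^\sigma)=\int\big(\operatorname{tr}(\sigma\Phi)+Q(\sigma)\big)\wedge T,\qquad Q(\sigma)=\sum_{a,b}\Psi(x_{ab})\,q_{ab},\tag{1.2}$$
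where $\Psi(x)=(e^{-x}+x-1)/x^2$. We have $\Psi(0)=\frac12$ and $(2+|x|)^{-1}\le\Psi(x)\le e^{|x|}$. Hence
$$Q(\sigma)\ge\tfrac12d|\sigma|\wedge d^c|\sigma|,\qquad \frac{q(\sigma)}{2+2|\sigma|}\le Q(\sigma)\le e^{2|\sigma|}q(\sigma),\tag{1.3}$$
and in particular
$$\mathcal E_T(|\sigma|)\le2\mathcal M_T(he^\sigma)+C\|\sigma\|_{\mu_T}.\tag{1.4}$$

The next lemma is essentially in [Do2].

**Lemma 1.1.** *For $T=\omega^m$, the number $M=\mathcal M_T(he^\sigma)$ is nonnegative and $\|\sigma\|_{\omega^n}\le C\,\Omega(M)$.*

**Proof.** The first term of (1.2) vanishes. By (1.3) and Cauchy–Schwarz,
$$\|\nabla\sigma\|_{L^1}^2\le CM(1+\|\sigma\|_{L^1}).$$
A stable bundle has no nonzero parallel trace free endomorphism, so $\|\sigma\|_{L^1}\le C\|\nabla\sigma\|_{L^1}$. Thus $\|\sigma\|_{L^1}\le C\Omega(M)$. Finally $\mathcal E_T(|\sigma|)\le 2M$, and we conclude by the Poincaré inequality for the function $|\sigma|$. ∎

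### 1.3 The heat flow

Let $T$ be a product of Kähler forms and let $\nu$ be a volume form. Then $K_{h'}=\Phi_{h'}\wedge T/\nu$ is the contraction of $\Phi_{h'}$ with a Hermitian metric on $X$. Donaldson's flow
$$h_t^{-1}\dot h_t=-K_{h_t}$$
has a smooth solution in $Met(E)$ for all $t\ge0$, from any initial metric. This is proved in [Do1] for Kähler metrics and in [Zh] for Hermitian ones; the trace free flow differs from the usual one by a conformal factor. As $T$ is closed,
$$\frac d{dt}\mathcal M_T(h_t)=-\|K_{h_t}\|^2_\nu,\qquad \frac d{dt}\|K_{h_t}\|_\nu^2=-2\int\tfrac i{2\pi}\operatorname{tr}(\partial_{h_t} K_{h_t}\wedge\bar\partial K_{h_t})\wedge T\le0 .\tag{1.5}$$
The same facts hold on a curve, where we also use that $\sup|K_{h_t}|$ does not increase. If the bundle on the curve is stable, then $h_t$ converges, along a sequence $t\to\infty$, to the solution of $K=0$ [Do1, Si].

## 2. Complete intersection curves

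Suppose that $\omega=c_1(L,h_L)$, and let $s=(s_1,\dots,s_m)\in H^0(X,L^k)^m$ be nonzero. Put
$$|\nabla s|_{\min}=\min_{\lambda\in\mathbb C^m,\ |\lambda|=1}\Big|\sum\lambda_i\nabla s_i\Big|,\qquad \kappa(s)=\log k+\log\frac{\sup_X|s|}{\inf_X(|s|+|\nabla s|_{\min})}.$$
At a maximum of $|s|$ we have $|\nabla s|_{\min}=0$, so $\kappa(s)\ge\log k$.

The number $\kappa(s)$ is finite exactly when $s$ vanishes transversally. In that case $Z=\{s=0\}$ is a smooth curve, connected by the Lefschetz theorem. By [AG, §2.3], $\kappa(s)$ equals $\log(\|s\|/\operatorname{dist}(s,\text{discriminant}))+O(\log k)$. We will not need this interpretation.

If $E|_Z$ is stable, its *Narasimhan–Seshadri metric* is the unique metric $h_Z$ on $E|_Z$ with $\Phi_{h_Z}=0$ and $\det h_Z=\det h|_Z$. If $c_1(E)=0$ in real cohomology, then $\det h$ is flat and $h_Z$ is the flat unitary metric.

# Part II. Comparison of the metrics

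We state the results here and deduce them from four estimates, which are proved in the third part.

## 3. Relation between the metrics

### 3.1 Statement of the results

**Theorem 3.1.** *Let $\omega_\psi=\omega+dd^c\psi$ be a Kähler form and put $\delta=\sup\psi-\inf\psi$. Let $he^\sigma\in Met(E)$ be the solution of $\Phi_{he^\sigma}\wedge\omega_\psi^m=0$, and let $\mu=\omega\wedge\omega_\psi^m$. Then*
$$\|\sigma\|_{\omega_\psi^n}+\|\sigma\|_\mu\le C(\sqrt\delta+\delta),$$
*and for every integer $\ell\ge1$,*
$$\mu\big\{|\sigma|>C(\delta^{\frac1{n+2}}+\ell\delta)\big\}\le4^{-\ell}.$$

**Theorem 3.2.** *There are constants $k_0,c,C$ with the following property. Let $k\ge k_0$, let $s\in H^0(X,L^k)^m$ vanish transversally along $Z$, and put $\delta=\kappa(s)/k$.*

1. *Every subbundle $0\ne S\subsetneq E|_Z$ satisfies*
$$\frac{\deg S}{\operatorname{rk}S}\le\frac{\deg E|_Z}r-c\,k^{n-1}.$$
*In particular, $E|_Z$ is stable.*

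2. *Writing $h_Z=he^\sigma$, we have*
$$\|\sigma\|_{\mu_Z}\le C(\sqrt\delta+\delta),\qquad\sup_Z|\sigma|\le C\big(\delta^{\frac1{n+2}}+\delta\log k\big).$$

3. *If $\sup_Z|\sigma|\le1$, the Chern connections on $E|_Z$ satisfy $\|\nabla^{h_Z}-\nabla^h\|_{\mu_Z}\le C\sqrt\delta$.*

Assertion 1 belongs to the circle of results [Bo, La], and our proof does not use them. The main point is assertion 2. It gives convergence in $L^2$ as soon as $\kappa=o(k)$, and uniform convergence as soon as $\kappa=o(k/\log k)$.

Give $H^0(X,L^k)^m$ the standard Gaussian measure of its $L^2$ inner product.

**Corollary 3.3.** *For almost every sequence of Gaussian sections $s^{(k)}\in H^0(X,L^k)^m$, the zero curves $Z_k$ have the following properties. The measures $\mu_{Z_k}$ converge to $\omega^n$. For every stable bundle $E$, writing $h_{Z_k}=he^{\sigma_k}$ for large $k$,*
$$\sup_{Z_k}|\sigma_k|=O\Big(\big(\tfrac{\log k}k\big)^{\frac1{n+2}}\Big),\qquad\|\nabla^{h_{Z_k}}-\nabla^h\|_{\mu_{Z_k}}=O\Big(\sqrt{\tfrac{\log k}k}\Big).$$
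*In particular, every $x\in X$ is a limit of points $x_k\in Z_k$, and $h(x)=\lim h_{Z_k}(x_k)$ for any such sequence.*

**Remark.** By [Wa], each $h_{Z_k}$ is, up to a conformal factor, a limit of metrics induced from Kempf–Ness minimizers on $H^0(Z_k,E\otimes L^\ell)$. So the finite dimensional problems on curves proposed in [Dr] determine the Yang–Mills metrics in every dimension.

### 3.2 Results of the third part that are used

In case (B) we always assume $k\ge k_0$, and we put $\kappa=\kappa(s)$ and $\delta=\kappa/k$.

**Result 1** (cf. §4.1). *Let $T$ be a $\delta$-product. Let $\alpha,\beta$ be semipositive closed $(1,1)$-forms with $\beta-\alpha=dd^c\varphi$ and $\sup\varphi-\inf\varphi\le\delta$. For every Lipschitz function $u$,*
$$\big|\,\|u\|_{\beta\wedge T}-\|u\|_{\alpha\wedge T}\big|\le3\sqrt{\delta\,\mathcal E_T(u)} .$$

**Result 2** (cf. §4.3 and §5.3). *There are constants $B,C$ such that*
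$$\mathcal M_T(he^\sigma)+B\delta\ge0,\qquad\|\sigma\|_{\mu_T}\le C\,\Omega\big(\mathcal M_T(he^\sigma)+B\delta\big).$$
*In case (A) this holds for all $\sigma$. In case (B) it holds whenever $\sup_Z|\sigma|\le\kappa$ and $\mathcal M_Z(he^\sigma)\le\kappa$.*

**Result 3** (cf. §4.4 and §5.3). *There are constants $a_0,C$ such that, in both cases, every Lipschitz function $u$ with $\mu_T\{u\ne0\}\le a\le a_0$ satisfies*
$$\|u\|^2_{\mu_T}\le C(\delta+a^{1/n})\,\mathcal E_T(u).$$

**Result 4** (cf. §5.3 and §6). *In case (B), $|\int f\,d\mu_Z-\int f\omega^n|\le C\delta\|f\|_{C^2}$ for every smooth function $f$ on $X$. For large $k$, a Gaussian section satisfies $\kappa(s)\le(n^2+3n+3)\log k$ with probability at least $1-Ck^{-2}$.*

### 3.3 Example

We first record a formula. Let $S\subset E|_Z$ be a subbundle of rank $r'$, with orthogonal projection $\Pi$. Put
$$D_S=k^{-m}\big(\deg S-\tfrac{r'}r\deg E|_Z\big),\qquad\sigma_t=-t\big(\Pi-\tfrac{r'}r\operatorname{Id}\big),\quad t>0.$$
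The Chern–Weil formula reads $D_S=\int\operatorname{tr}(\Pi\Phi)\wedge T-\mathcal E_Z(\Pi)$. The only nonzero block of $\partial\Pi$ maps $S$ to $S^\perp$, and there $x_{ab}=t$. So (1.2) gives
$$\mathcal M_Z(he^{\sigma_t})=-tD_S-(1-e^{-t})\,\mathcal E_Z(\Pi)\le-tD_S .\tag{3.1}$$

We now show that the linear growth in Theorem 3.1 cannot be improved. Take $X=\mathbb P^2$, $E=T\mathbb P^2$, and a line $Z=\{s=0\}$ with $\sup|s|=1$. The subbundle $\mathcal O(2)\subset E|_Z$ has $D_S=\frac12$.

Fix a smooth convex function $\chi$ with $\chi(x)=x$ for $x\ge0$ and $\chi$ constant for $x\le-1$. Put
$$\psi=\chi\big(\log(|s|^2/\varepsilon^2)\big)+\log\varepsilon^2 .$$
Then $\omega_\psi\ge0$ and $\delta=\log\varepsilon^{-2}+O(1)$. The function $\psi-\log|s|^2$ is supported near $Z$ and has $L^1$ norm $O(\varepsilon^2)$.

Extend $\Pi$ smoothly near $Z$, and cut off $\sigma_t$ further away. Near $Z$, the integrand of (1.2) has $C^2$ norm $O(e^t)$. The Poincaré–Lelong formula and (3.1) then give
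$$\mathcal M_{\omega_\psi}(he^{\sigma_t})\le-t/2+C\varepsilon^2e^t .$$
Taking $t=\log\varepsilon^{-2}$ gives $\inf\mathcal M_{\omega_\psi}\le-\delta/2+C$. This remains true for the Kähler form $\omega_{(1-\tau)\psi}$ when $\tau$ is small. On the other hand, (1.2) gives $\mathcal M_T(he^\sigma)\ge-C\|\sigma\|_{\mu_T}$. So the Yang–Mills metric of this Kähler form satisfies $\|\sigma\|_\mu\ge c\delta$ for large $\delta$.

### 3.4 Proofs

We start with an iteration of De Giorgi type.

**Lemma 3.4.** *In either case, suppose that $|\Phi_{he^\sigma}\wedge T|\le C\mu_T$, with the norm taken for $he^\sigma$, and that $\|\sigma\|_{\mu_T}\le C\Omega(\delta)$. Then for each $\ell\ge1$ there is $t_\ell$ with $0<t_\ell\le C'(\delta^{1/(n+2)}+\ell\delta)$ such that*
$$\mu_T\{|\sigma|>t_\ell\}\le4^{-\ell},\qquad\int(|\sigma|-t_\ell)_+\,d\mu_T\le C'(1+\delta)4^{-\ell}.$$

**Proof.** Take $t_0=A(\delta^{1/(n+2)}+\delta)$, with $A$ a large constant. By Chebyshev's inequality,
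$$\mu_T\{|\sigma|>t_0\}\le b_0:=\min(a_0,1,\delta^{n/(n+2)}).$$
Put $b_\ell=4^{-\ell}b_0$. Suppose that $\mu_T\{|\sigma|>t_\ell\}\le b_\ell$, and let $w=(|\sigma|-t_\ell)_+$.

By (1.1), $dd^c|\sigma|\wedge T\ge-C\mu_T$ near the support of $w$. Hence
$$\mathcal E_T(w)\le C\int w\,d\mu_T\le Cb_\ell^{1/2}\|w\|_{\mu_T}.$$
Result 3 then gives $\|w\|_{\mu_T}\le C_1(\delta+b_\ell^{1/n})b_\ell^{1/2}$. This implies the bound on $\int w\,d\mu_T$.

Set $t_{\ell+1}=t_\ell+2C_1(\delta+b_\ell^{1/n})$. Chebyshev's inequality gives $\mu_T\{|\sigma|>t_{\ell+1}\}\le b_{\ell+1}$. Summing the increments gives the bound on $t_\ell$. ∎

#### Proof of Theorem 3.1

We may assume $\delta>0$. The metric $he^\sigma$ minimizes $\mathcal M_T$ for $T=\omega_\psi^m$, so $\mathcal M_T(he^\sigma)\le0$. Result 2 gives $\|\sigma\|_\mu\le C\Omega(\delta)$.

By (1.4), $\mathcal E_T(|\sigma|)\le C\Omega(\delta)$. Result 1 then gives the bound for the measure $\omega_\psi^n$. The last assertion is Lemma 3.4. ∎

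#### Proof of Theorem 3.2

*Assertion 1.* Let $c_1\le1$ be a small constant, and suppose that some subbundle has $D_S\ge-c_1$. Take $t=\kappa/\sqrt r$ in (3.1). Then
$$t/\sqrt2\le|\sigma_t|\le\kappa,\qquad \mathcal M_Z(he^{\sigma_t})\le c_1t\le\kappa .$$
So Result 2 applies. As $\Omega(x)\le1+2x$, it gives
$$t\le C\,(1+c_1t+\kappa/k).$$
Choose $c_1$ with $Cc_1\le\frac12$. Since $t=\kappa/\sqrt r$ and $\kappa\ge\log k$, the inequality is impossible for large $k$, whatever the curve. Hence $D_S<-c_1$ for every $S$.

*Assertion 2.* Let $he^{\sigma(t)}$ be the heat flow on $Z$ starting from $h|_Z$, with $\nu=\mu_Z$. By §1.3, for all $t$,
$$\mathcal M_Z(he^{\sigma(t)})\le0,\qquad|\Phi_{he^{\sigma(t)}}\wedge T|\le C\mu_Z .$$
Consider a time at which $\sigma=\sigma(t)$ satisfies $\sup_Z|\sigma|\le\kappa$. Result 2 gives $\|\sigma\|_{\mu_Z}\le C\Omega(\delta)$, so Lemma 3.4 applies.

Put $w=(|\sigma|-t_\ell)_+$. It satisfies $dd^cw\ge-C\omega$ on $Z$. Let $x\in Z$, and take coordinates $z$ centred at $x$ on a ball of fixed radius $\rho_0$. The function $w+C|z|^2$ is nonnegative and subharmonic on the part of $Z$ in this ball. The mean value inequality on complex curves, a case of [MS], gives for $\rho\le\rho_0$
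$$w(x)\le C\rho^{-2}\int_Zw\,\omega+C\operatorname{Area}(Z\cap\{|z|<\rho\}).$$
By Lelong's monotonicity, this area is at most $C\rho^2k^m$. Take $\rho=\rho_0k^{-m}$. Then
$$w(x)\le Ck^{3m}(1+\delta)4^{-\ell}+Ck^{-m}.$$
With $\ell$ a large constant multiple of $\log k$, the right side is at most $C\delta$, because $\delta\ge1/k$. Thus
$$\sup_Z|\sigma|\le C\big(\delta^{\frac1{n+2}}+\delta\log k\big).\tag{3.2}$$

The right side of (3.2) is at most $C(1+\kappa\log k/k)$. This is less than $\kappa/2$ for $k\ge k_0$, with $k_0$ independent of $Z$. Since $\sigma(0)=0$, continuity shows that $\sup_Z|\sigma(t)|$ never reaches $\kappa$. So both estimates hold for all $t$. By assertion 1 the flow converges to $h_Z$ along a sequence of times, and the estimates pass to the limit.

*Assertion 3.* Put $J=\int\operatorname{tr}(\sigma\Phi)\wedge T$ and $\mathcal E=\mathcal E_Z(\sigma)$. Since $\mathcal M_Z(h_Z)\le0$, formulas (1.2) and (1.3) give $\mathcal E/4\le-J$.

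For $0<t\le1$, convexity gives $\mathcal M_Z(he^{t\sigma})\le0$. So Result 2 and (1.3) yield
$$-B\delta\le\mathcal M_Z(he^{t\sigma})\le tJ+e^2t^2\mathcal E .$$
Taking $t=1/(8e^2)$ gives $-J\le\mathcal E/8+C\delta$, and hence $\mathcal E\le C\delta$. The difference of the two connections is $e^{-\sigma}\partial e^\sigma$, whose norm is at most $C|\partial\sigma|$. ∎

#### Proof of Corollary 3.3

By Result 4 and the Borel–Cantelli lemma, almost surely $\kappa(s^{(k)})=O(\log k)$. This event does not involve $E$. On it, Theorem 3.2 gives the two estimates, and Result 4 gives the convergence of the measures. ∎

# Part III. Change of potential and concentrated forms

This part is technical. Section 4 proves the estimates for $\delta$-products. Section 5 builds a product concentrated along a curve and transfers the estimates to the curve. Section 6 treats random sections.

## 4. Variation of the functional with the potential

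In proving Results 2 and 3 we may assume that the $\omega_i$ are Kähler. Indeed, we can replace $\psi_i$ by $(1-\tau)\psi_i$ and let $\tau\to0$ in the final inequalities, with $\sigma$ or $u$ fixed.

We replace the factors of $T$ by $\omega$ one at a time. For $0\le j\le m$, put
$$T_j=\omega^j\wedge\omega_{j+1}\wedge\dots\wedge\omega_m,\qquad\mu_j=\omega\wedge T_j,$$
and write $\mathcal M_j,\mathcal E_j$ for the corresponding functionals. For $j<m$, put
$$S_j=\omega^j\wedge\omega_{j+2}\wedge\dots\wedge\omega_m,\qquad\nu_j=\omega_{j+1}^2\wedge S_j .$$
Then $T_j=\omega_{j+1}\wedge S_j$ and $T_{j+1}=\omega\wedge S_j$. Also $\nu_j=\omega_{j+1}\wedge T_j$ and $\mu_j=\omega_{j+1}\wedge T_{j+1}$. So Result 1 compares $\nu_j$ with $\mu_j$ in terms of $\mathcal E_j$, and it compares $\mu_j$ with $\mu_{j+1}$ in terms of $\mathcal E_{j+1}$.

### 4.1 Change of measure

**Proof of Result 1.** We may assume $|\varphi|\le\delta/2$. Put
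$$a=\|u\|_{\alpha\wedge T},\qquad b=\|u\|_{\beta\wedge T},\qquad\mathcal E=\mathcal E_T(u),\qquad G^2=\int u^2\,d\varphi\wedge d^c\varphi\wedge T .$$
Stokes' formula and Cauchy–Schwarz give
$$|b^2-a^2|=2\Big|\int u\,du\wedge d^c\varphi\wedge T\Big|\le2G\sqrt{\mathcal E},$$
$$G^2=-\int\varphi u^2(\beta-\alpha)\wedge T-2\int\varphi u\,du\wedge d^c\varphi\wedge T\le\tfrac\delta2(a+b)^2+\delta G\sqrt{\mathcal E}.$$
Hence $G\le\delta\sqrt{\mathcal E}+\sqrt{\delta/2}\,(a+b)$, and therefore
$$|b-a|(a+b)\le2\delta\mathcal E+\sqrt{2\delta\mathcal E}\,(a+b).$$
Since $|b-a|\le a+b$, this forces $|b-a|\le3\sqrt{\delta\mathcal E}$. ∎

### 4.2 Change of one factor

**Proposition 4.1.** *Let $h_1\in Met(E)$. Let $h_2$ be the value at time $\delta$ of the heat flow for $(T_j,\nu_j)$ starting from $h_1$. Put $D=\mathcal M_j(h_1)-\mathcal M_j(h_2)\ge0$. Then*
$$\mathcal M_{j+1}(h_2)\le\mathcal M_j(h_1)-\tfrac12D+C\delta,\qquad\|\operatorname{dist}(h_1,h_2)\|_{\nu_j}^2\le\delta D .$$

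**Proof.** Along any path in $Met(E)$, the Bianchi identity gives
$$dd^c\operatorname{tr}(h_t^{-1}\dot h_t\,\Phi_{h_t})=-\tfrac12\tfrac d{dt}\operatorname{tr}(\Phi_{h_t}\wedge\Phi_{h_t}).$$
Since $T_{j+1}-T_j=-dd^c\psi_{j+1}\wedge S_j$, integration by parts yields
$$\mathcal M_{j+1}(h_2)-\mathcal M_j(h_2)=\tfrac12\int\psi_{j+1}\big(\operatorname{tr}(\Phi_{h_2}\wedge\Phi_{h_2})-\operatorname{tr}(\Phi\wedge\Phi)\big)\wedge S_j .\tag{4.1}$$
The term in $\Phi$ contributes at most $C\delta\int\omega^2\wedge S_j=CV\delta$.

For the other term we use Alexandrov's inequality for mixed discriminants [Al]. For every real $(1,1)$-form $\gamma$, it says that
$$\frac{\gamma^2\wedge S_j}{\nu_j}\le\Big(\frac{\gamma\wedge T_j}{\nu_j}\Big)^2 .$$
Apply it to the components of $\Phi_{h_2}$ in an orthonormal basis of the $h_2$-Hermitian endomorphisms. We get
$$\operatorname{tr}(\Phi_{h_2}\wedge\Phi_{h_2})\wedge S_j\le|K_{h_2}|^2\nu_j .$$
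As $0\le\psi_{j+1}\le\delta$, the right side of (4.1) is at most $\frac\delta2\|K_{h_2}\|^2_{\nu_j}+C\delta$.

By (1.5), $D$ is the integral of $\|K\|^2_{\nu_j}$ over the time interval $[0,\delta]$, and the integrand does not increase. So $\delta\|K_{h_2}\|_{\nu_j}^2\le D$, which proves the first inequality.

At each point, $\operatorname{dist}(h_1,h_2)\le\int_0^\delta|K|\,dt$. Cauchy–Schwarz gives the second inequality. ∎

The same proof applies to a real Lipschitz function $v$, regarded as the metric $e^v$ on the trivial line bundle. Then $\mathcal M_j=\frac12\mathcal E_j$, the flow is the linear heat equation, and there is no term in $\Phi$. The solution $v'$ at time $\delta$ is smooth and satisfies
$$\mathcal E_j(v')\le\mathcal E_j(v),\qquad\mathcal E_{j+1}(v')\le\mathcal E_j(v),\qquad\|v-v'\|^2_{\nu_j}\le\delta\,\mathcal E_j(v).\tag{4.2}$$

### 4.3 Proof of Result 2 for products

We prove the result for $T_j$, with a constant $B_j\ge0$, by descending induction on $j$. For $j=m$ it is Lemma 1.1.

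Assume it for $j+1$. Let $h_1=he^\sigma$, and let $h_2=he^{\sigma'}$ be given by Proposition 4.1. Put $Y=\mathcal M_j(h_1)+B_j\delta$. If $B_j$ is large enough, then
$$Y\ge\big(\mathcal M_{j+1}(h_2)+B_{j+1}\delta\big)+\tfrac12D+\delta .$$
The three terms on the right are nonnegative. Therefore $Y\ge\delta$ and $D\le2Y$, and the induction hypothesis gives
$$\|\sigma'\|_{\mu_{j+1}}\le C\Omega(Y).$$
Moreover $\mathcal M_{j+1}(h_2)$, $\mathcal M_j(h_2)$ and $\mathcal M_j(h_1)$ are all at most $Y$.

We now apply Result 1 three times, bounding the energies by (1.4). We also use that $\sqrt{\delta(Y+x)}\le C\Omega(Y)$ whenever $x\le C\Omega(Y)$. In succession,
$$\|\sigma'\|_{\mu_j}\le\|\sigma'\|_{\mu_{j+1}}+C\sqrt{\delta(Y+\|\sigma'\|_{\mu_{j+1}})}\le C\Omega(Y),$$
$$\|\sigma'\|_{\nu_j}\le\|\sigma'\|_{\mu_j}+C\sqrt{\delta(Y+\|\sigma'\|_{\mu_j})}\le C\Omega(Y),$$
$$\|\sigma\|_{\nu_j}\le\|\sigma'\|_{\nu_j}+\sqrt{\delta D}\le C\Omega(Y),$$
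$$\|\sigma\|_{\mu_j}\le\|\sigma\|_{\nu_j}+C\sqrt{\delta(Y+\|\sigma\|_{\mu_j})}\le C\Omega(Y)+\tfrac12\|\sigma\|_{\mu_j}.$$
The third line uses the triangle inequality $\big||\sigma|-|\sigma'|\big|\le\operatorname{dist}(h_1,h_2)$. The last line is the required estimate. ∎

### 4.4 Proof of Result 3 for products

We may assume $a>0$ and $\mathcal E:=\mathcal E_T(u)>0$. Starting from $v_0=u$, define $v_1,\dots,v_m$ by (4.2), and put $v=v_m$. Then $\mathcal E_m(v)\le\mathcal E$.

Let $F:\mathbb R\to\mathbb R$ be 1-Lipschitz. Composition with $F$ does not increase energies. By (4.2) and Result 1, consecutive terms of the list
$$\|F(v_j)\|_{\mu_j},\quad\|F(v_j)\|_{\nu_j},\quad\|F(v_{j+1})\|_{\nu_j},\quad\|F(v_{j+1})\|_{\mu_j},\quad\|F(v_{j+1})\|_{\mu_{j+1}}$$
differ by at most $3\sqrt{\delta\mathcal E}$. Hence
$$\big|\,\|F(u)\|_{\mu_T}-\|F(v)\|_{\omega^n}\big|\le C\sqrt{\delta\mathcal E}.\tag{4.3}$$

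Take $t=\sqrt{\delta\mathcal E/a}$ and $F(x)=\min(|x|,t)$. Then $\|F(u)\|_{\mu_T}\le t\sqrt a=\sqrt{\delta\mathcal E}$, so
$$\|F(v)\|_{\omega^n}\le Ct\sqrt a .$$
It follows that $\{|v|>t\}$ has $\omega^n$-measure at most $Ca$, which is less than $V/2$ if $a_0$ is small. The Sobolev inequality of $(X,\omega)$ and Hölder's inequality then give
$$\|(|v|-t)_+\|^2_{\omega^n}\le Ca^{1/n}\mathcal E .$$
Since $|v|=F(v)+(|v|-t)_+$, we get $\|v\|^2_{\omega^n}\le C(\delta+a^{1/n})\mathcal E$. We conclude by (4.3) with $F(x)=x$. ∎

## 5. Forms concentrated along a curve

Normalize $\sup|s|=1$. Put $\Lambda=e^\kappa\ge k$ and $\varepsilon=\Lambda^{-N}$, where $N$ is a large constant to be fixed below. We write $O^*(\varepsilon)$ for a quantity bounded by $C\Lambda^p\varepsilon$, with $C$ and $p$ independent of $k$, $s$ and $N$.

### 5.1 Construction of the product

With $\chi$ as in §3.3, put
$$\rho_i=\log(|s_i|^2/\varepsilon^2),\qquad\psi_i=k^{-1}\chi(\rho_i).$$
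These functions $\psi_i$ are smooth, and their oscillation is at most $(1+2N\kappa)/k\le3N\delta$. Off the zeros of $s_i$ we have $dd^c\rho_i=-k\omega$. So $\omega_i=\omega+dd^c\psi_i$ satisfies
$$k\omega_i=(1-\chi'(\rho_i))\,k\omega+g(s_i)\,\tfrac i{2\pi}\nabla s_i\wedge\overline{\nabla s_i}\ \ge0,\qquad g(w)=\frac{\chi''(\log(|w|^2/\varepsilon^2))}{|w|^2}.\tag{5.1}$$
Here $0\le g\le C\varepsilon^{-2}$ and $\int_{\mathbb C}g(w)\frac i{2\pi}dw\wedge d\bar w=\int\chi''=1$.

After adding constants to the $\psi_i$, the form $T^\varepsilon=\omega_1\wedge\dots\wedge\omega_m$ is a $3N\delta$-product. It is supported in the tube
$$W=\{|s_i|\le\varepsilon\ \text{ for all }i\}.$$

### 5.2 Integration in the tube

Cauchy's estimates bound the first three covariant derivatives of $s$ by fixed powers of $\Lambda$. By the definition of $\kappa$, we have $|\nabla s|_{\min}\ge1/(2\Lambda)$ wherever $|s|\le1/(2\Lambda)$. The implicit function theorem therefore applies on balls whose radius is a fixed negative power of $\Lambda$. For $N$ large it gives the following facts.

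The nearest point projection $P$ onto $Z$ is smooth near $W$, and every $x\in W$ is at distance $O^*(\varepsilon)$ from $y=P(x)$. Identify the fibres of $TX$, $L^k$ and $E$ at $x$ and $y$ by parallel transport along the normal geodesic. Then
$$dP_x=\operatorname{pr}_{T_yZ}+O^*(\varepsilon),\qquad\nabla s(x)=\nabla s(y)+O^*(\varepsilon).$$
In particular, the complex line $H_x=\ker\nabla s(x)$ is within $O^*(\varepsilon)$ of $T_yZ$.

Let $w(x)\in(L_y^k)^m$ be the transport of $s(x)$. The map $x\mapsto(y,w)$ identifies $W$ with the bundle of polydiscs $\{|w_i|\le\varepsilon\}$ over $Z$. Along a fibre of $P$, the differential of $w$ is $\nabla s(y)+O^*(\varepsilon)$.

For a real 2-form $\beta$ and a complex line $H$, write $\beta(H)$ for the ratio of the restrictions of $\beta$ and $\omega$ to $H$.

**Lemma 5.1.** *Let $\beta$ be a real 2-form on $W$. Let $f$ and $b\ge0$ be functions on $Z$ such that, for $x\in W$ and $y=P(x)$,*
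$$|\beta(x)|\le b(y),\qquad\beta(H_x)=f(y)+O^*(\varepsilon)\,b(y).$$
*Then*
$$\int\beta\wedge T^\varepsilon=\int_Zf\,d\mu_Z+O^*(\varepsilon)\int_Zb\,d\mu_Z .$$

**Proof.** Put
$$\Theta=\bigwedge_i\tfrac i{2\pi}\nabla s_i\wedge\overline{\nabla s_i},\qquad G(w)=\prod_i g(w_i),$$
and let $d\lambda=\bigwedge_i\frac i{2\pi}dw_i\wedge d\bar w_i$ be the measure on the fibres of $P$. Each fibre has measure $\varepsilon^{2m}$, and $\int G\,d\lambda=1$.

Expand $k^mT^\varepsilon$ using (5.1). Every term other than $G\Theta$ contains at most $m-1$ factors $g$, so it has norm $O^*(\varepsilon)\,\varepsilon^{-2m}$.

The form $\Theta$ is decomposable with kernel $H_x$, so $\beta\wedge\Theta=\beta(H_x)\,\omega\wedge\Theta$. By the facts above,
$$\omega\wedge\Theta=(1+O^*(\varepsilon))\,P^*\omega\wedge d\lambda,\qquad\omega^n\le C\Lambda^p\,P^*\omega\wedge d\lambda .$$
Consequently
$$k^m\beta\wedge T^\varepsilon=\big(f(y)\,G(w)+O^*(\varepsilon)\,\varepsilon^{-2m}\,b(y)\big)\,P^*\omega\wedge d\lambda .$$
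Integrating over the fibres gives the lemma. ∎

### 5.3 Transfer to the curve

We use finitely many estimates of the form $O^*(\varepsilon)$. Fix $N$ so large that, for $k\ge k_0$, all of them are at most $\Lambda^{-4}$. Objects defined near $W$ are extended to $X$ by a cutoff, which does not affect integrals against $T^\varepsilon$.

**Proof of Result 3 on $Z$.** Put $U=u\circ P$. Apply Lemma 5.1 to the forms
$$\mathbf 1_{\{U\ne0\}}\,\omega,\qquad U^2\omega,\qquad dU\wedge d^cU .$$
In each case we may take $b=Cf$. So the measure of $\{U\neq0\}$, the squared norm of $U$ and its energy, computed with $T^\varepsilon$, are within a factor 2 of the same quantities for $u$ on $Z$. Result 3 for $T^\varepsilon$ gives the claim, after halving $a_0$. ∎

**Proof of Result 2 on $Z$.** Let $\sigma$ be defined on $Z$, with $|\sigma|\le\kappa$ and $\mathcal M_Z(he^\sigma)\le\kappa$. By (1.2) and (1.3),
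$$\mathcal E_Z(\sigma)\le C\kappa^2 .$$
Extend $\sigma$ to $\tilde\sigma$ by parallel transport along the normal geodesics. Then $\tilde\sigma(x)$ has the same eigenvalues as $\sigma(y)$. As the curvature of $h$ is bounded,
$$\nabla\tilde\sigma=(\nabla\sigma)\circ dP+O^*(\varepsilon)\,|\sigma| .$$

The coefficients of the quadratic form $Q$ are at most $e^{2\kappa}=\Lambda^2$. This is where the bound on $|\sigma|$ is needed. So Lemma 5.1 applies with
$$\beta=\operatorname{tr}(\tilde\sigma\Phi)+Q(\tilde\sigma),\qquad f=\big(\operatorname{tr}(\sigma\Phi)+Q(\sigma)\big)(TZ),\qquad b=C\Lambda^{3}(1+|\nabla\sigma|^2).$$
It gives
$$\mathcal M_{T^\varepsilon}(he^{\tilde\sigma})\le\mathcal M_Z(he^\sigma)+O^*(\varepsilon)\,(1+\mathcal E_Z(\sigma))\le\mathcal M_Z(he^\sigma)+\delta .$$
The same lemma gives $\|\sigma\|_{\mu_Z}\le2\|\tilde\sigma\|_{\mu_{T^\varepsilon}}$. Result 2 for the $3N\delta$-product $T^\varepsilon$ now gives the claim, with larger constants. ∎

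**Proof of the first assertion of Result 4.** Lemma 5.1 with $\beta=f\omega$ shows that $\int f\,d\mu_Z$ and $\int f\omega\wedge T^\varepsilon$ differ by at most $C\delta\|f\|_{C^1}$. In the notation of §4, applied to $T^\varepsilon$,
$$\int f\omega\wedge(T^\varepsilon-\omega^m)=\sum_j\int\psi_{j+1}\,dd^cf\wedge\omega\wedge S_j .$$
The right side is at most $C\delta\|f\|_{C^2}$ in absolute value. ∎

## 6. Random sections

We prove the second assertion of Result 4. Estimates of this type are also in [AG].

By the peak section construction [Ti], for large $k$ every 1-jet of $L^k$ of norm one is the jet of a section of $L^2$ norm at most $C$. So at each point $x$ the independent Gaussian vectors $(s_i(x),\nabla s_i(x))$ have covariance at least $c\operatorname{Id}$.

Suppose that $|s(x)|+|\nabla s(x)|_{\min}\le t$. Then all the $|s_i(x)|$ are at most $t$. Moreover, some $\nabla s_i(x)$ lies within $\sqrt m\,t$ of the span of the other $n-2$ covectors, and this span has complex codimension at least 2. Conditioning on the other sections, we obtain
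$$\mathbb P\big(|s(x)|+|\nabla s(x)|_{\min}\le t\big)\le Ct^{2m+4}=Ct^{2n+2}.\tag{6.1}$$

Put $R=k^{n+1}$. We have $\sup|s|^2\le Ck^n\|s\|_{L^2}^2$ and $\mathbb E\|s\|^2_{L^2}\le Ck^n$. By Markov's inequality, $\sup|s|\le R$ outside an event of probability $Ck^{-2}$.

When $\sup|s|\le R$, the function $|s|+|\nabla s|_{\min}$ is $CkR$-Lipschitz. If its infimum is at most $t$, then it is at most $Ct$ at some point of a fixed net of mesh $t/(kR)$. This net has at most $C(kR/t)^{2n}$ points. By (6.1), the probability of this event is at most $C(kR)^{2n}t^2$.

Take $t=k^{-1}(kR)^{-n}$. With probability at least $1-Ck^{-2}$, we then have
$$\kappa(s)\le\log k+\log(R/t)=(n^2+3n+3)\log k .\qquad∎$$
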